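\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\QC}{\mathrm{QC}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\im}{\operatorname{im}}

\title{Quasiconformal realization and isotopy on 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

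\begin{document}

\begin{abstract}
We give an obstruction to making topological families of 4-manifolds quasiconformal.
It produces a locally linear involution of a smooth 4-manifold that is not conjugate to a quasiconformal map, and a topological bundle with smoothable fiber that has no fiberwise quasiconformal structure.
It also shows that topological isotopy does not imply quasiconformal isotopy in dimension four, in contrast with every other dimension.
The kernel of $\pi_0(\QC(X))\to\pi_0(\Homeo(X))$ can contain subgroups with free abelian quotients of any prescribed rank.
The obstruction is an integer-valued homomorphism, defined by counting instantons along paths of measurable conformal structures.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and overview}

Sullivan \cite{Su79} proved that, outside dimension four, every topological manifold has a quasiconformal structure and every homeomorphism between quasiconformal manifolds can be approximated by quasiconformal ones.
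Donaldson and Sullivan \cite{DS89} extended Yang--Mills theory to this category and showed that both existence and uniqueness of quasiconformal structures fail in dimension four.
Their theorems concern a single manifold. We study the corresponding problems for symmetries and families of a manifold that is already smooth.

For a closed oriented smooth 4-manifold $X$, let $\QC(X)$ be the group of orientation-preserving homeomorphisms $f$ of class $W^{1,4}$ that satisfy $|Df|^4\le K\det Df$ almost everywhere, for some constant $K$.
It contains all orientation-preserving bi-Lipschitz homeomorphisms.
We give it the $C^0$-topology and write $\QC_0(X)$ for the path component of the identity.
Thus a \emph{quasiconformal isotopy} is a topological isotopy through quasiconformal maps, with no bound imposed on their dilatations.
In dimensions other than four, Sullivan's theorems imply that
\begin{equation}\label{eq:map}
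\pi_0(\QC(X))\longrightarrow \pi_0(\Homeo^+(X))
\end{equation}
is a bijection.

The smooth analogue of \eqref{eq:map} has a kernel in dimension four, as Ruberman \cite{Ru98} first showed.
Many exotic diffeomorphisms are now known, including examples on the manifolds that we use below \cite{KMT23,Qiu24,BT25}.
These results do not decide whether \eqref{eq:map} is injective.
Most of them rest on Seiberg--Witten theory, which is not available for quasiconformal maps.
Moreover, an exotic diffeomorphism may become trivial in $\QC(X)$.
The one on $S^4$ found by Kang, Park and Taniguchi \cite{KPT26} can be supported in a ball, so the Alexander trick puts it in $\QC_0(S^4)$.

We construct:
\begin{enumerate}
\item[(i)] isometries of order two of an intersection form, all of whose quasiconformal realizations have infinite order up to isotopy (Theorem~\ref{thm:constraint});
\item[(ii)] locally linear involutions and topological bundles that cannot be made quasiconformal (Theorem~\ref{thm:action});
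\item[(iii)] subgroups of the kernel of \eqref{eq:map} that surject onto $\Z^r$, for every $r$ (Theorem~\ref{thm:isotopy}).
\end{enumerate}

\subsection{A constraint on quasiconformal realization}

Let $X$ be closed, oriented, smooth and simply-connected, with $b^+(X)=2$.
Call an isometry $\varphi$ of $H^2(X;\Z)$ a \emph{reversing involution} if $\varphi^2=1$ and the sublattice fixed by $\varphi$ is negative-definite.
For $w\in H^2(X;\Z/2)$, put
\[
m(\varphi,w)=\#\bigl(\{e\in H^2(X;\Z)\mid \varphi e=e,\ e^2=-4,\ e\equiv w \bmod 2\}/\pm\bigr).
\]

\begin{thm}\label{thm:constraint}
Let $\varphi$ be a reversing involution such that $m(\varphi,w)$ is odd for some $w\ne0$.
Then every $g\in\QC(X)$ with $g^*=\varphi$ has infinite order in $\pi_0(\QC(X))$.
\end{thm}

\subsection{Involutions and bundles}

Theorem~\ref{thm:constraint} applies to the action on cohomology of an explicit topological involution.

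\begin{thm}\label{thm:action}
For $n\ge19$, the manifold $X=2\CP^2\#n(-\CP^2)$ has a locally linear involution $\iota$ with the following properties.
\begin{itemize}
\item[(i)] It is topologically isotopic to a diffeomorphism.
\item[(ii)] For every smooth structure on $X$, it is neither conjugate nor isotopic to a quasiconformal map of finite order.
\item[(iii)] For every smooth structure on $X$, the structure group of the bundle $(X\times S^2)/(\iota,-1)\to\RP^2$ does not reduce to $\QC(X)$.
\end{itemize}
\end{thm}

By (i), the bundle in (iii) is smoothable over $\RP^1$.

\subsection{Exotic quasiconformal homeomorphisms}

\begin{thm}\label{thm:isotopy}
Let $r\ge1$, $n\ge16r+3$ and $X=2\CP^2\#n(-\CP^2)$.
There are diffeomorphisms $F_1,\dots,F_r$ of $X$, topologically isotopic to the identity, which generate a subgroup of $\pi_0(\QC(X))$ that surjects onto $\Z^r$.
In particular, for $n\ge19$ the kernel of \eqref{eq:map} contains an element of infinite order.
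\end{thm}

Together with \cite{KPT26}, this shows that smooth, quasiconformal and topological isotopy are three different equivalence relations on diffeomorphisms of 4-manifolds.

\subsection{Scheme of the proof}

Fix a non-zero class $w\in H^2(X;\Z/2)$ for which the set
\[
\cE=\{e\in H^2(X;\Z)\mid e^2=-4,\ e\equiv w \bmod 2\}
\]
is non-empty. All of the theorems above follow from the next one.

\begin{thm}\label{thm:hom}
There are a subgroup $T_w$ of index at most two in the group of cohomologically trivial elements of $\QC(X)$, and a homomorphism $N_w:T_w\to\Z$, with the following properties.
\begin{itemize}
\item[(i)] $\QC_0(X)\subset T_w$, and $N_w$ vanishes on $\QC_0(X)$.
\item[(ii)] If $g\in\QC(X)$ induces a reversing involution $\varphi$ that fixes $w$, then $g^2\in T_w$ and $N_w(g^2)\equiv m(\varphi,w) \bmod 2$.
\end{itemize}
\end{thm}

The number $N_w(f)$ counts $SO(3)$-instantons along a path from a conformal structure to its pull-back by $f$, as in \cite{Ru98}.
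It is corrected by winding numbers around walls. Winding numbers play a similar role in the Seiberg--Witten theory of \cite{Qiu24,BT25}.
The bundle has so little energy that bubbling cannot occur, and the calculation comes down to counting reducibles, as in Fintushel--Stern \cite{FS84}.
The analysis of measurable conformal structures is that of \cite{DS89}, and we prove the statements that we need.

Two difficulties are specific to quasiconformal maps.
First, they do not preserve the Sobolev spaces in use. We deal with this by comparing kernels and cokernels across exponents (Proposition~\ref{prop:natural}).
Second, a quasiconformal isotopy need not move a conformal structure continuously, so it does not give a family of equations.
We therefore define $N_w$ on an abstract group and obtain (i) algebraically, by showing that the elements of $\QC_0(X)$ are products of commutators.

The device of squaring a map that acts by $-1$ on a maximal positive subspace, that is, of obstructing a family over $\RP^2$, is due to Konno, Mallick and Taniguchi \cite{KMT23}.
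They apply it to diffeomorphisms, using Baraglia's Seiberg--Witten constraint \cite{Ba21}.
Theorem~\ref{thm:hom}(ii) is an instanton counterpart of their obstruction.

\subsection{Structure of the paper}

Section~\ref{sec:input} collects facts about quasiconformal maps.
Section~\ref{sec:inst} sets up the moduli spaces and proves that they are compact.
Section~\ref{sec:count} counts their points in one-parameter families.
Section~\ref{sec:proofs} proves the theorems, and Section~\ref{sec:problems} lists some questions.

\section{Input from quasiconformal theory}\label{sec:input}

\subsection{Fragmentation}

We use the following form of Sullivan's deformation theorem. Unlike his approximation theorem, it holds in every dimension.

\begin{thm}[Sullivan \cite{Su79}; see {\cite[Section 3]{TV81}}]\label{thm:frag}
Let $\mathcal U$ be a finite open cover of a closed smooth manifold.
There is a $C^0$-neighborhood of the identity in which every quasiconformal homeomorphism, whatever its dilatation, is a finite composition of quasiconformal homeomorphisms that are compactly supported in members of $\mathcal U$.
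\end{thm}

The cited sources prove the quasiconformal version of the Edwards--Kirby local deformation theorem. The factorization follows from it by induction on the cover, as in \cite[Corollary 1.3]{EK71}.

Call $f\in\QC(X)$ \emph{local} if it is compactly supported in a coordinate chart diffeomorphic to $\R^4$. Local maps act trivially on cohomology.

\begin{lem}\label{lem:perfect}
Every local map is a commutator of two local maps, and every element of $\QC_0(X)$ is a product of local maps.
\end{lem}

\begin{proof}
The first statement is Mather's swindle \cite{Ma71}.
Choose coordinates in which $f$ is supported in $\{1/2<|x|<1\}$.
Let $h$ be a compactly supported diffeomorphism of $\R^4$ that equals $x\mapsto x/2$ on the unit ball.
The maps $h^jfh^{-j}$, $j\ge0$, have disjoint supports shrinking to the origin, and all have the dilatation of $f$.
Their product $G$ is a homeomorphism that is quasiconformal off the origin. Since points are removable, $G$ is quasiconformal.
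From $G=f\,hGh^{-1}$ we get $f=[G,h]$.

For the second statement, subdivide an isotopy to write the map as a product of quasiconformal maps close to the identity, and apply Theorem~\ref{thm:frag}.
\end{proof}

\subsection{Pull-back of forms}

For $2<p<4$, put $p^*=4p/(4-p)>4$.
A map $f\in\QC(X)$ is differentiable with positive Jacobian $J$ almost everywhere. It preserves null sets, and the change of variables formula holds for it.
By Gehring's theorem \cite{Ge73}, $J\in L^{1+s}$ for some $s>0$.
H\"older's inequality then shows that, given $p$, the pull-backs
\begin{equation}\label{eq:pull}
f^*:L^p(\Lambda^2)\to L^{p'}(\Lambda^2),\qquad
f^*:L^{p^*}(\Lambda^1)\to L^{p'^*}(\Lambda^1),\qquad
f^*:W^{1,p^*}\to W^{1,p'^*}
\end{equation}
are bounded for all $p'>2$ close enough to $2$.
They commute with $d$ and with wedge products.
Pull-back also preserves closed $L^2$ 2-forms and induces the usual map on $H^2(X;\R)$. See \cite[Section 2]{DS89}.

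\section{Instantons for measurable conformal structures}\label{sec:inst}

From now on $X$, $w$ and $\cE$ are as in Theorem~\ref{thm:hom}.
Let $P$ be the $SO(3)$-bundle with $w_2=w$ and $p_1=-4$, and let $\fg$ be its adjoint bundle.
By \cite{DW59}, an $SO(3)$-bundle over $X$ is determined by $w_2$ and $p_1$, and $p_1\equiv w_2^2 \bmod 4$.

The anti-self-dual moduli space of $P$ has formal dimension $-2p_1-3(1+b^+)=-1$.
By the generic metrics theorems \cite[Section 4.3]{DK90}, we may fix a smooth metric $g_0$ for which it is empty.
The bundles $\Lambda^\pm$, the operator $d^*$ and the plane $\cH^+$ of self-dual harmonic forms all refer to $g_0$.

\subsection{Conformal structures and periods}

A \emph{conformal structure} is a measurable bundle map $\mu:\Lambda^-\to\Lambda^+$ with $\|\mu\|_\infty<1$. Its anti-self-dual forms are the graph of $\mu$, which is the kernel of
\[
\pi_\mu\omega=\omega^+-\mu\,\omega^-.
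\]
Let $\cC\subset L^\infty$ be the convex set of conformal structures, and put $\cC_k=\{\|\mu\|_\infty\le k\}$ for $k<1$.
Pulling back anti-self-dual forms by $f\in\QC(X)$ defines a smooth map $f^*:\cC\to\cC$, which carries each $\cC_k$ into some $\cC_{k'}$.
Paths, loops and homotopies in $\cC$ are understood to be smooth maps into $L^\infty$. We reparametrize paths when concatenating them.

Let $S$ be the pseudodifferential operator of order zero defined by $S(d^+a)=d^-a$ and $S(\cH^+)=0$.
By Stokes' theorem its $L^2$ norm is $1$. By interpolation its $L^p$ norm tends to $1$ as $p\to2$, also on vector-valued forms.
So there is $p_k\in(2,4)$ such that $1-\mu S$ is uniformly invertible on $L^p$, by its Neumann series, for $\mu\in\cC_k$ and $2\le p\le p_k$. For such $\mu$ and $p$,
\begin{equation}\label{eq:est}
\pi_\mu da=(1-\mu S)\,d^+a,\qquad \|da\|_p\le C\|\pi_\mu da\|_p .
\end{equation}
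The same argument works on $\R^4$. After decreasing $p_k$, we may assume that the Euclidean estimate
\begin{equation}\label{eq:estloc}
\|\nabla a\|_p\le C\bigl(\|d^*a\|_p+\|\pi_\mu da\|_p\bigr)
\end{equation}
holds for compactly supported $a$ in the charts of a fixed finite atlas.

Identify $H^2(X;\R)$ with the harmonic forms, and define
\[
\Pi_\mu:H^2(X;\R)\to\cH^+,\qquad \Pi_\mu h=\operatorname{pr}_{\cH^+}(1-\mu S)^{-1}\pi_\mu h .
\]
This is a projection onto $\cH^+$.
By \eqref{eq:est}, its kernel $H^-_\mu$ consists of the classes represented by closed $L^2$ forms $\omega$ with $\pi_\mu\omega=0$. The representative is unique.
Such a form satisfies $\int\omega\wedge\omega=\|\mu\omega^-\|^2-\|\omega^-\|^2$.
Hence $H^-_\mu$ is a point of the contractible manifold $\D$ of maximal negative-definite subspaces of $H^2(X;\R)$, and $H^-_{f^*\mu}=f^*H^-_\mu$.

For $e\in\cE$, the \emph{wall} $W_e=\{H\in\D\mid e\in H\}$ has codimension two. The walls form a locally finite family.
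We say that $\mu$ is \emph{off the walls} if $H^-_\mu$ lies on none of them.
For a loop $\ell$ in $\D\setminus W_e$, project $e$ to $\cH^+$ along the subspaces $\ell(t)$, and let $\wind_e(\ell)$ be the winding number of the resulting loop about $0$.
For a loop that avoids all walls, only finitely many of these numbers are non-zero.

\begin{lem}\label{lem:paths}
Any two structures off the walls are joined by a path off the walls.
Any loop off the walls is homotopic, off the walls, to the boundary of a disc of smooth conformal structures whose periods are transverse to all walls.
\end{lem}

\begin{proof}
If $\mu_j\to\mu$ in $L^2$ within $\cC_k$, then multiplication by $\mu_j$ converges strongly on $L^2$. The Neumann series gives $\Pi_{\mu_j}\to\Pi_\mu$.
So being off the walls is an open condition on $\cC_k$ for the $L^2$ topology.

Mollifying in local orthonormal frames, with a partition of unity, preserves $\cC_k$. It converges in $L^2$, uniformly on compact families.
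Thus linear interpolation joins a given point or loop, off the walls, to one that consists of smooth structures.
On smooth structures the period map is transverse to each $W_e$ \cite[Proposition 4.3.14]{DK90}.
A generic path of smooth structures therefore misses the walls, and a generic disc is transverse to them.
\end{proof}

\subsection{Connections}

Fix a smooth connection $A_0$, and put
\[
\Omega_p=\{a\in L^{p^*}(\Lambda^1\otimes\fg)\mid d_{A_0}a\in L^p\},\qquad \cA_p=A_0+\Omega_p .
\]
The group $\cG_p$ of gauge transformations of class $W^{1,p^*}\subset C^0$ acts smoothly on $\cA_p$, and curvatures lie in $L^p$.
We write $\cB_p$ for the quotient and $\cB_p^*$ for its irreducible part.

The operator $d_A^*d_A:W^{1,p^*}\to W^{-1,p^*}$ is a compact perturbation of a smooth Laplacian, and its kernel is $\ker d_A$.
Hence $\Omega_p=\im d_A\oplus\ker d_A^*$, and the slice theorem holds with its usual proof.
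Elliptic regularity gives $\ker d_A^*\subset W^{1,p}$.
Smooth connections are dense, and the Coulomb condition is symmetric in the two connections involved.
So every connection is gauge equivalent to one in Coulomb gauge relative to a smooth connection, and $\cB_p$ is the usual space of $W^{1,p}$ connections modulo gauge.
In particular, $\cB_p^*$ is a connected Banach manifold. It has $C^2$ bump functions because $p>2$.

Suppose that a gauge transformation $u\ne1$ fixes $A$.
Its rotation angle is constant. As $\pi_1(X)=1$, its axes are spanned by a parallel unit section $\xi$ of $\fg$.
Two independent parallel sections would trivialize $P$.
Thus the stabilizer of $A$ is $U(1)$, and $\fg=\R\xi\oplus L$ with $e=c_1(L)\in\cE$.
For a given $e$, the possible sections $\xi$ form one gauge orbit.
A reducible solution of $\pi_\mu F_A=0$ of type $\pm e$ exists exactly when $\Pi_\mu e=0$, and it is then unique up to gauge.

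Let $\mu\in\cC_k$ and $2<p\le p_k$, and consider
\[
D_{A,\mu}=d_A^*\oplus\pi_\mu d_A:W^{1,p}\longrightarrow L^p .
\]
Add a complement to $\fg$ to make it trivial. By \eqref{eq:est}, the enlarged operator differs from $(1\oplus(1-\mu S))(d^*\oplus d^+)$ by compact terms.
So $D_{A,\mu}$ is Fredholm. Its index is $-1$, by convexity of $\cC_k$.

The same factorization gives elliptic regularity between exponents in $(2,p_k]$.
Suppose that a solution is of class $W^{1,p}$ and is in Coulomb gauge relative to a smooth connection.
The quadratic term of the equation lies in $L^{p^*/2}$, and $p^*/2>p$.
After finitely many steps we find that the solution is of class $W^{1,p_k}$.
Two connections in $\cA_p$ that are related by $\cG_{p'}$, with $p'<p$, are related by $\cG_p$.
Therefore the moduli space
\[
M(\mu)=\{[A]\in\cB_p\mid\pi_\mu F_A=0\}
\]
does not depend on $p\in(2,p_k]$. By our choice of $g_0$, we have $M(0)=\emptyset$.

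\subsection{Compactness}

We use two theorems of Uhlenbeck \cite{Uh82}, for $2<q<4$. See also \cite{We04}.
\begin{itemize}
\item[(U1)] A $W^{1,q}$ connection on the unit ball with $\|F\|_2$ small has a gauge in which its connection form $a\in W^{1,q}$ satisfies $d^*a=0$ and $\|a\|_{W^{1,2}}\le C\|F\|_2$.
\item[(U2)] A sequence of $W^{1,q}$ connections with curvature bounded in $L^q$ on a compact 4-manifold has a subsequence that converges weakly in $W^{1,q}$ after gauge transformations. The same holds locally on the complement of a finite set.
\end{itemize}

\begin{prop}\label{prop:compact}
Let $\{\mu_t\}_{t\in T}$ be a compact family in $\cC_k$, and let $2<p<p_k$. Then $\bigcup_t\{t\}\times M(\mu_t)$ is compact in $T\times\cB_p$.
\end{prop}

\begin{proof}
Fix $q\in(p,p_k)$. We first prove a small-energy estimate.
Take a solution on a coordinate ball with $\|F\|_2$ small. Rescale to the unit ball and use the gauge (U1).
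For a cut-off function $\chi$, the estimate \eqref{eq:estloc} and the equation give
\[
\|\chi a\|_{W^{1,q}}\le C\|a\|_4\|\chi a\|_{q^*}+C\|a\|_4 .
\]
The first term on the right can be absorbed. So there is $\epsilon>0$ such that, after rescaling,
\begin{equation}\label{eq:eps}
\|F\|_{L^q(B_{1/2})}\le C\|F\|_{L^2(B_1)}\qquad\text{whenever }\|F\|^2_{L^2(B_1)}\le\epsilon .
\end{equation}

Now let $A_j$ be solutions for $\mu_j$, where $\mu_j\to\mu$ in $L^\infty$.
Put $\rho(A)=|F_A^-|^2-|F_A^+|^2$, normalized so that $\int\rho(A)=-p_1$.
For a solution, $\rho(A)=|F_A^-|^2-|\mu F_A^-|^2\ge c|F_A|^2$, where $c>0$ depends only on $k$.
Pass to a subsequence along which the measures $|F_{A_j}|^2$ converge weakly. Let $Z$ be the finite set of atoms of the limit that have mass at least $\epsilon/2$.
By \eqref{eq:eps} and (U2), we may assume that $A_j$ converges weakly in $W^{1,q}_{\mathrm{loc}}(X\setminus Z)$ to a solution $A$ for $\mu$.

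Suppose that $Z\ne\emptyset$. Lower semicontinuity gives
\begin{equation}\label{eq:loss}
0\le\int_{X\setminus Z}\rho(A)<4 .
\end{equation}
Consider concentric annuli of fixed shape that shrink to a point of $Z$, and rescale them to unit size.
The energy of $A$ on them tends to zero. By \eqref{eq:eps}, the $L^q$ norm of its curvature tends to zero on a slightly smaller annulus.
The annulus is simply-connected. So by (U2) there are, along a subsequence, trivializations in which the connection forms tend weakly to $0$ in $W^{1,q}$.
These forms tend to $0$ in $L^4$, and their exterior derivatives tend to $0$ in $L^2$.
We may therefore cut them off and extend by the product connection over the inner ball, creating curvature that tends to $0$ in $L^2$.

Doing this at each point of $Z$ gives bundles $P'$ over $X$ with $w_2(P')=w$ and
\[
-p_1(P')=\int_{X\setminus Z}\rho(A)+o(1).
\]
Since $p_1(P')\equiv0 \bmod 4$, the integral in \eqref{eq:loss} is zero.
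Then $A$ is flat on the simply-connected manifold $X\setminus Z$, which forces $w=0$. This is a contradiction.

Hence $Z=\emptyset$, and $b_j=A_j-A$ tends weakly to $0$ in $W^{1,q}(X)$, and so strongly in $L^{p^*}$.
The equations give $\pi_{\mu_j}d_{A_0}b_j\to0$ in $L^p$. By \eqref{eq:est}, $d_{A_0}b_j\to0$ in $L^p$. Thus $A_j\to A$ in $\cA_p$.
\end{proof}

\section{One-parameter families}\label{sec:count}

\subsection{The count}

We recall the Euler number of a Fredholm section; see \cite{Br96}.
Let $s$ be a Fredholm section of index zero of a Banach bundle $E$. Assume that its determinant line is oriented and its zero set $Z$ is compact.
Choose a $C^2$ bundle map $\sigma:\R^N\to E$ near $Z$ that surjects onto the cokernels along $Z$. It is harmless to let $\sigma$ depend also on $v\in\R^N$.
Near $Z\times\{0\}$, the set
\[
\widetilde Z=\{(x,v)\mid s(x)=\sigma v\}
\]
is an oriented $N$-manifold. The Euler number of $s$ is the degree over $0$ of the map $v:\widetilde Z\to\R^N$.
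It is independent of the choices and additive over components of $Z$. It is invariant under cobordisms with compact zero set.

The determinant line of $D_{A,\mu}$ is trivial over the contractible space $\cA_p\times\cC_k$. The gauge group preserves its orientations by Donaldson's theorem \cite{Do87}.
We fix one orientation, for all $p$ and $k$ at once.

Let $\gamma$ be off the walls. Assume that it is either a loop, or a path whose two endpoints have empty moduli spaces.
The section $(t,[A])\mapsto\pi_{\gamma(t)}F_A$ on the product of the parameter space with $\cB_p^*$ has index zero.
Its zero set is compact by Proposition~\ref{prop:compact}, because there are no reducible solutions.
Let $n(\gamma)\in\Z$ be its Euler number. This number is additive under concatenation of paths and changes sign under reversal.

\subsection{Naturality}

\begin{prop}\label{prop:natural}
There is a homomorphism $\varepsilon$ from $\{f\in\QC(X)\mid f^*w=w\}$ to $\{\pm1\}$ such that
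\[
M(f^*\mu)\cong M(\mu),\qquad n(f^*\gamma)=\varepsilon(f)\,n(\gamma).
\]
Moreover, $n(\gamma)$ does not depend on the exponent $p$.
\end{prop}

\begin{proof}
\emph{Step 1: the map on moduli spaces.}
The bundle $f^*P$ is topologically isomorphic to $P$. Its transition functions are of class $W^{1,p'^*}$ for $p'$ close to $2$.
Approximate an isomorphism by a partition-of-unity sum of locally constant matrices, and take its orthogonal part. This gives an isomorphism of class $W^{1,p'^*}$, and any two such isomorphisms differ by a gauge transformation.

By \eqref{eq:pull}, we obtain a bounded affine map $f^*:\cA_p\to\cA_{p'}$. It is gauge equivariant and induces a smooth map $\cB_p^*\to\cB_{p'}^*$.
We take $p'$ so close to $2$ that the results of Section~\ref{sec:inst} apply to the pulled-back structures.
Define
\[
\Phi:L^p(\Lambda^+\otimes\fg)\to L^{p'}(\Lambda^+\otimes\fg),\qquad \Phi\eta=\pi_{f^*\mu}f^*\eta .
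\]
Then $\Phi\pi_\mu=\pi_{f^*\mu}f^*$, so $\Phi$ intertwines the two equations.
Applying the construction to $f^{-1}$, and using the independence of the moduli spaces from the exponent, we see that $f^*:M(\mu)\to M(f^*\mu)$ is a bijection.
Over compact families it is a homeomorphism, by Proposition~\ref{prop:compact}.

\emph{Step 2: determinant lines.}
Let $A$ be any irreducible connection, and put $T_A=\Omega_p/\im d_A$.
Let $\Gamma:\Omega_p\to C^0(\fg)$ be a compact operator with $\Gamma d_A\xi=\xi$ for all $\xi$. The formula
\[
D_\Gamma a=\pi_\mu\bigl(d_Aa-[F_A,\Gamma a]\bigr)
\]
defines an operator on $T_A$.
For the standard choice $\Gamma=(d_A^*d_A)^{-1}d_A^*$, it is the restriction of $\pi_\mu d_A$ to the slice.
Other choices change it by a compact operator, which is zero when $A$ is a solution.
The choices form a convex set. So $D_\Gamma$ is always Fredholm of index $-1$, and its determinant line inherits our orientation.

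Let $\Gamma'$ be the standard choice at $f^*A$, and put $\Gamma=(f^{-1})^*\Gamma'f^*$.
This is an allowed choice, because pull-back preserves $C^0$. We have
\[
D_{\Gamma'}\circ f^*=\Phi\circ D_\Gamma .
\]

The map $f^*:T_A\to T_{f^*A}$ is injective. Indeed, if $f^*a=d_{f^*A}\xi'$, then $a=d_A\xi$ for the continuous section $\xi=(f^{-1})^*\xi'$. This equation shows that $\xi\in W^{1,p^*}$.
The map $\Phi$ has dense range. Its range contains all bounded sections supported where $Df$ and $(Df)^{-1}$ are bounded by a constant, and these sets exhaust $X$ up to a null set.

Thus the induced map on kernels is injective and the induced map on cokernels is surjective.
The two indices are equal, so both maps are isomorphisms.
They give an isomorphism of determinant lines over the connected space $\cB_p^*\times\cC_k$.
Let $\varepsilon(f)$ be its sign with respect to the fixed orientations.
Convexity of the set of choices of $\Gamma$ shows that $\varepsilon$ is multiplicative.
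For $f=\mathrm{id}$ the sign is $+1$ for any $p'\le p$, as one sees at a smooth connection with $\mu=0$. Hence $\varepsilon(f)$ does not depend on the exponents.

\emph{Step 3: Euler numbers.}
Let $s$ and $s'$ be the sections that define $n(\gamma)$ and $n(f^*\gamma)$, with zero sets $Z$ and $Z'$. Choose $\sigma$ and $\widetilde Z$ for $s$.
The map $(t,[A],v)\mapsto(t,[f^*A],v)$ is an immersion along $Z\times\{0\}$ and is injective on that set.
So it embeds a neighborhood of $Z\times\{0\}$ in $\widetilde Z$.

Extend $\Phi\circ\sigma$ from the image of this embedding to a bundle map $\sigma'$ on a neighborhood, using bump functions.
By Step 2, $\sigma'$ surjects onto the cokernels along $Z'$.
The resulting $N$-manifold $\widetilde Z'$ contains the embedded $N$-manifold, which contains $Z'\times\{0\}$. The two manifolds therefore agree near $Z'\times\{0\}$.
This identification respects the maps to $\R^N$ and multiplies orientations by $\varepsilon(f)$.
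The formula for $n(f^*\gamma)$ follows. The case $f=\mathrm{id}$ gives the last assertion.
\end{proof}

\subsection{Wall crossing}

Write $H^-_\gamma$ for the path $t\mapsto H^-_{\gamma(t)}$ in $\D$.

\begin{prop}\label{prop:wall}
There are signs $\delta_e$, indexed by $\cE/\pm$, such that every loop $\gamma$ off the walls satisfies
\[
n(\gamma)=\sum_{e\in\cE/\pm}\delta_e\wind_e(H^-_\gamma).
\]
\end{prop}

\begin{proof}
Choose a representative $e$ of each pair, and a section $\xi$ of type $e$.
At a connection that preserves $\xi$, the operator $D_{A,\mu}$ splits into two parts.
The scalar part has no kernel. By \eqref{eq:est}, its cokernel is identified with $\R\oplus\cH^+$, continuously in $\mu$.
The part acting on $L$-valued forms is complex linear. Its complex index is $1$, since the total index is $-1$.
This splitting orients the determinant line.
The pairs $(A,\mu)$ in question form a connected set, so this orientation differs from the fixed one by a constant sign $\delta'_e$.
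The sign does not depend on $\xi$, because the possible $\xi$ form one gauge orbit.

Both sides of the formula are invariant under homotopies off the walls.
By Lemma~\ref{lem:paths}, we may assume that $\gamma$ bounds a disc $\{\mu_t\}$ of smooth structures that is transverse to the walls.
Over the disc there are finitely many reducible solutions, one for each zero of each map $t\mapsto\Pi_{\mu_t}e$.

At such a solution, transversality says that the two parameter directions map isomorphically onto the summand $\cH^+$ of the cokernel.
The Kuranishi model is therefore a map $\C^{m+1}\to\C^m$, for some $m\ge0$, that is equivariant for the scalar action of $U(1)$.
Delete the part of the model over a small ball in $\C^{m+1}$.
On the new boundary, the equation reduces to a section of $\mathcal O(1)^{\oplus m}$ over $\CP^m$, whose Euler number is $1$.
Up to a universal sign, this boundary contributes $\delta'_e$ times the local degree of $t\mapsto\Pi_{\mu_t}e$.

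The remaining zero set is compact by Proposition~\ref{prop:compact}. So $n(\gamma)$ is the sum of these contributions.
For each $e$, the local degrees add up to $\wind_e(H^-_\gamma)$.
\end{proof}

\section{Proofs of the results}\label{sec:proofs}

\subsection{The homomorphism}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Let $T_w$ consist of the maps $f\in\QC(X)$ with $f^*=1$ on $H^2(X;\Z)$ and $\varepsilon(f)=1$.
For $f\in T_w$, the moduli spaces $M(0)$ and $M(f^*0)$ are both empty.
By Lemma~\ref{lem:paths}, there is a path $\gamma$ from $0$ to $f^*0$ off the walls.
Since $f^*=1$, the path $H^-_\gamma$ is a loop. Put
\[
N_w(f)=n(\gamma)-\sum_{e\in\cE/\pm}\delta_e\wind_e(H^-_\gamma).
\]
By Proposition~\ref{prop:wall}, this does not depend on $\gamma$.

If $\gamma_1$ and $\gamma_2$ are paths for $f_1,f_2\in T_w$, then $\gamma_2\cdot f_2^*\gamma_1$ is a path for $f_1f_2$.
The path $f_2^*\gamma_1$ has the same periods as $\gamma_1$. It has the same count by Proposition~\ref{prop:natural}.
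Hence $N_w$ is a homomorphism.

By Lemma~\ref{lem:perfect}, each local map is a commutator of local maps.
So $\varepsilon$ is trivial on local maps, and they lie in $T_w$.
For the same reason, $N_w$ vanishes on them. The second part of Lemma~\ref{lem:perfect} now gives (i).

Let $g$ and $\varphi$ be as in (ii). Then $\varepsilon(g^2)=\varepsilon(g)^2=1$, so $g^2\in T_w$.
Choose a path $\gamma$ from $0$ to $g^*0$ off the walls, and put $\ell=H^-_\gamma$.
We compute $N_w(g^2)$ with the path $\gamma\cdot g^*\gamma$. Its count is $(1+\varepsilon(g))\,n(\gamma)$, which is even. Therefore
\[
N_w(g^2)\equiv\lambda(\ell\cdot\varphi\ell) \bmod 2,\qquad\text{where}\quad \lambda=\sum_{e\in\cE/\pm}\wind_e \bmod 2 .
\]

The number $\lambda$ of a loop is the mod $2$ intersection number of a spanning disc with the walls. It is invariant under $\varphi$, since $\varphi$ permutes the walls.
Let $\ell'$ be any other path that avoids the walls and joins a point of $\D$ to its image under $\varphi$.
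The complement of the walls is connected, so in it the loops $\ell\cdot\varphi\ell$ and $\ell'\cdot\varphi\ell'$ differ in homology by a class of the form $c+\varphi c$.
They thus have the same value of $\lambda$, and we may choose $\ell$ as we like.

The $(-1)$-eigenspace of $\varphi$ contains positive planes.
Choose one, $V$, that is orthogonal to none of the countably many non-zero vectors $e-\varphi e$ with $e\in\cE$.
Then $H_0=V^\perp$ is a fixed point of $\varphi$ in $\D$, and it lies on $W_e$ exactly when $\varphi e=e$.

The points near $H_0$ are graphs of linear maps $u:H_0\to V$, and $\varphi$ acts by $u\mapsto-u\circ\varphi$.
If $\varphi e=e$, then $W_e$ is given there by $u(e)=0$.
Take $\ell$ in a small invariant ball about $H_0$ that meets no other wall.
Along $\ell$, the vector $u(e)$ travels from some $v\ne0$ to $-v$. Along $\varphi\ell$, it follows the negative of that path.
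Its total winding number is odd.
So each of the $m(\varphi,w)$ walls through $H_0$ contributes $1$ to $\lambda$, and no other wall contributes. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constraint}]
Since $m(\varphi,w)>0$, the set $\cE$ is non-empty and $\varphi$ fixes $w$.
By Theorem~\ref{thm:hom}, $N_w(g^{2j})=jN_w(g^2)\ne0$ for $j\ne0$.
Hence $g^{2j}\notin\QC_0(X)$.
\end{proof}

\subsection{The examples}

Let $E$ be the negative-definite $E_8$ lattice, and let $H$ be the hyperbolic plane.
For $X=2\CP^2\#n(-\CP^2)$ with $n\ge16r+3$, the classification of odd indefinite forms gives
\begin{equation}\label{eq:lattice}
H^2(X;\Z)\cong 2H\oplus(E\oplus E)^{\oplus r}\oplus\langle-1\rangle^{\oplus(n-16r-2)} .
\end{equation}
Let $\varphi_i$ exchange the two copies of $E$ in the $i$-th block and act by $-1$ on all other summands.
Fix $\alpha\in E$ with $\alpha^2=-2$, and let $w_j$ be the reduction modulo $2$ of the vector $(\alpha,\alpha)$ in the $j$-th block.
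Each $\varphi_i$ is a reversing involution that fixes every $w_j$.

\begin{lem}\label{lem:count}
We have $m(\varphi_i,w_j)=1$ if $i=j$, and $m(\varphi_i,w_j)=0$ otherwise.
\end{lem}

\begin{proof}
The vectors of square $-4$ fixed by $\varphi_i$ are the vectors $(x,x)$ in the $i$-th block with $x^2=-2$.
Such a vector reduces to $w_j$ exactly when $i=j$ and $x\equiv\alpha \bmod 2E$.
In that case $(x+\alpha)/2$ and $(x-\alpha)/2$ lie in $E$, and their squares add up to $-2$.
As $E$ is even and definite, one of them is zero. So $x=\pm\alpha$.
\end{proof}

We need two classical facts about these manifolds.
Since $X$ is the connected sum of $S^2\times S^2$ with an indefinite simply-connected manifold, every isometry of $H^2(X;\Z)$ is induced by a diffeomorphism \cite{Wa64}.
Two homeomorphisms of $X$ with the same action on $H^2(X;\Z)$ are topologically isotopic \cite{Pe86,Qu86,GGHKP}.

\begin{proof}[Proof of Theorem~\ref{thm:isotopy}]
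Choose diffeomorphisms $g_i$ with $g_i^*=\varphi_i$, and put $F_i=g_i^2$.
Each $F_i$ is topologically isotopic to the identity.
By Theorem~\ref{thm:hom} and Lemma~\ref{lem:count}, the $F_i$ lie in every $T_{w_j}$, and the matrix $(N_{w_j}(F_i))$ is congruent to the identity modulo $2$.
So $(N_{w_1},\dots,N_{w_r})$ maps the subgroup of $\pi_0(\QC(X))$ generated by the $F_i$ onto a subgroup of finite index in $\Z^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:action}]
The product of two reflections is an involution of $S^2\times S^2$, and complex conjugation is an involution of $-\CP^2$.
Both act by $-1$ on $H^2$, and both have a fixed surface.
Form the equivariant connected sum, at fixed points, of two copies of the first and $n-18$ copies of the second.
Then attach, at the two points of a free orbit, two copies of Freedman's manifold with intersection form $E$, and let the involution exchange them.

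The resulting manifold has the form \eqref{eq:lattice} with $r=1$, and its Kirby--Siebenmann invariant vanishes.
It is therefore homeomorphic to $X$ \cite{Fr82}.
This gives a locally linear involution $\iota$ of $X$ with $\iota^*=\varphi_1$.
Statement (i) follows from the two facts recalled above.

Give $X$ any smooth structure.
A homeomorphism conjugate or isotopic to $\iota$ induces a reversing involution for which some $m(\varphi,w)$ equals $1$, with $w\ne0$.
If it is quasiconformal, it has infinite order by Theorem~\ref{thm:constraint}. This proves (ii).

A reduction as in (iii) would give a monodromy homomorphism $\pi_1(\RP^2)\to\pi_0(\QC(X))$.
The image of the generator would have order two and would induce an involution conjugate to $\varphi_1$.
This again contradicts Theorem~\ref{thm:constraint}.
\end{proof}

\section{Problems}\label{sec:problems}

Our invariants are indexed by classes in $H^2(X;\Z/2)$, so they give only finite rank on a fixed manifold.
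Invariants of higher degree would require control of bubbling.

\begin{ques}
Can the kernel of \eqref{eq:map} be infinitely generated?
\end{ques}

The bound $n\ge19$ comes from the lattice in Lemma~\ref{lem:count}.
Exotic diffeomorphisms of $2\CP^2\#n(-\CP^2)$ exist already for $n\ge10$ \cite{Qiu24,BT25}.

\begin{ques}
For which $n$ is \eqref{eq:map} injective on $2\CP^2\#n(-\CP^2)$?
\end{ques}

By the Alexander trick, a product of diffeomorphisms supported in balls lies in $\QC_0(X)$.

\begin{ques}
Is every diffeomorphism in $\QC_0(X)$ a product of diffeomorphisms supported in balls?
\end{ques}

\begin{thebibliography}{GGHKP}

\bibitem[Ba21]{Ba21} D. Baraglia, \emph{Constraints on families of smooth 4-manifolds from Bauer--Furuta invariants}, Algebr. Geom. Topol. 21 (2021).

\bibitem[BT25]{BT25} D. Baraglia and J. Tomlin, \emph{Exotic diffeomorphisms of 4-manifolds with $b_+=2$}, arXiv:2511.13976.

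\bibitem[Br96]{Br96} R. Brussee, \emph{The canonical class and the $C^\infty$ properties of K\"ahler surfaces}, New York J. Math. 2 (1996).

\bibitem[DW59]{DW59} A. Dold and H. Whitney, \emph{Classification of oriented sphere bundles over a 4-complex}, Ann. of Math. 69 (1959).

\bibitem[Do87]{Do87} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. 26 (1987).

\bibitem[DK90]{DK90} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[DS89]{DS89} S. K. Donaldson and D. P. Sullivan, \emph{Quasiconformal 4-manifolds}, Acta Math. 163 (1989).

\bibitem[EK71]{EK71} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem[FS84]{FS84} R. Fintushel and R. J. Stern, \emph{$SO(3)$-connections and the topology of 4-manifolds}, J. Differential Geom. 20 (1984).

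\bibitem[Fr82]{Fr82} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[GGHKP]{GGHKP} D. Gabai, D. Gay, D. Hartman, V. Krushkal and M. Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.

\bibitem[Ge73]{Ge73} F. W. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. 130 (1973).

\bibitem[KPT26]{KPT26} S. Kang, J. Park and M. Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the 4-sphere}, arXiv:2611.37808.

\bibitem[KMT23]{KMT23} H. Konno, A. Mallick and M. Taniguchi, \emph{Exotic Dehn twists on 4-manifolds}, arXiv:2306.08607.

\bibitem[Ma71]{Ma71} J. N. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology 10 (1971).

\bibitem[Pe86]{Pe86} B. Perron, \emph{Pseudo-isotopies et isotopies en dimension quatre dans la cat\'egorie topologique}, Topology 25 (1986).

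\bibitem[Qiu24]{Qiu24} H. Qiu, \emph{Exotic diffeomorphisms on 4-manifolds with $b_2^+=2$}, arXiv:2409.07009.

\bibitem[Qu86]{Qu86} F. Quinn, \emph{Isotopy of 4-manifolds}, J. Differential Geom. 24 (1986).

\bibitem[Ru98]{Ru98} D. Ruberman, \emph{An obstruction to smooth isotopy in dimension 4}, Math. Res. Lett. 5 (1998).

\bibitem[Su79]{Su79} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in Geometric Topology (Athens, Ga., 1977), Academic Press, 1979.

\bibitem[TV81]{TV81} P. Tukia and J. V\"ais\"al\"a, \emph{Lipschitz approximation and quasiconformal extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981).

\bibitem[Uh82]{Uh82} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).

\bibitem[Wa64]{Wa64} C. T. C. Wall, \emph{Diffeomorphisms of 4-manifolds}, J. London Math. Soc. 39 (1964).

\bibitem[We04]{We04} K. Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society, 2004.

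\end{thebibliography}

\end{document}
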